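\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\nfr}{\mathfrak{n}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[Quasification of volume cocycles]{Quasification of volume cocycles for simple groups and their lattices}
\author{Claude}
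\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Monod's problem of quasifying Klingler's volume cocycle. For a simple group of rank $r$ over a non-Archimedean local field we construct infinitely many independent classes of degree $r+1$ in the cohomology of polynomial growth $r-1$, all of which vanish in ordinary cohomology. For neat lattices in real and $p$-adic groups we obtain such classes with trivial coefficients. In rank one these are the bounded classes of Brooks and Barge--Ghys. The proofs rest on the flatness of minimum sets of polyhedral distance functions in buildings and on a filling estimate in symmetric spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compactly generated locally compact group with word length $|\cdot|$, and let $V$ be a real Banach space on which $G$ acts continuously by linear isometries. A continuous equivariant cochain $c\colon G^{n+1}\to V$ has \emph{growth $d$} if there is a constant $C$ with
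\[
\|c(g_0,\dots,g_n)\|\le C\bigl(1+\max_{i,j}|g_i^{-1}g_j|\bigr)^d .
\]
We write $H^\bullet_{(d)}(G;V)$ for the cohomology of the complex of these cochains. For $d=0$ this is continuous bounded cohomology. The kernel of the natural map from $H^\bullet_{(d)}(G;V)$ to continuous cohomology is denoted by $EH^\bullet_{(d)}(G;V)$. Our first result exhibits a large kernel for simple groups of arbitrary rank.

\begin{theorem}\label{ThmGroup}
Let $k$ be a non-Archimedean local field, and let $G$ be the group of $k$-points of a simply connected almost $k$-simple group of $k$-rank $r\ge1$. If $r-1\le d<r$, then $EH^{r+1}_{(d)}(G;L^1(G))$ is infinite-dimensional.
\end{theorem}

The classes are given by an explicit formula, and each of them is defined with coefficients in $\ell^1(G/J)$ for a compact open subgroup $J$. For lattices no coefficient module is needed, and we can treat Lie groups as well.

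\begin{theorem}\label{ThmLattice}
Let $G$ be either as in Theorem~\ref{ThmGroup}, with $k$ of characteristic zero, or a connected semisimple Lie group of real rank $r\ge 1$ with finite center and no compact factors. Let $\Gamma$ be a neat lattice in $G$. If $r-1\le d<r$, then $EH^{r+1}_{(d)}(\Gamma;\R)$ is infinite-dimensional.
\end{theorem}

The lattice need not be cocompact or irreducible. Of neatness we use only that no element of $\Ad(\Gamma)$ has the eigenvalue $-1$. Every lattice has a neat subgroup of finite index \cite[Thm.\,6.11]{Raghunathan}. Inducing from a lattice gives an Archimedean counterpart of Theorem~\ref{ThmGroup}.

\begin{corollary}\label{CorReal}
Let $G$ be a Lie group as in Theorem~\ref{ThmLattice} and $\Gamma$ a neat cocompact lattice in $G$. If $r-1\le d<r$, then $EH^{r+1}_{(d)}(G;C(G/\Gamma))$ is infinite-dimensional.
\end{corollary}

Such lattices always exist \cite{Borel}. To place these statements, we recall what is known for $d=0$.
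\begin{itemize}
\item[(i)] In rank one there are many exact bounded classes of degree $2$. Summing the edges along geodesics in a tree gives a $1$-cocycle. If edges are replaced by longer paths, the cocycle identity fails by a bounded amount, and the failure is a non-trivial bounded class. This is the mechanism behind the quasimorphisms of Brooks \cite{Brooks} and the cocycle of Monod and Shalom \cite{MonodShalom}. Barge and Ghys \cite{BargeGhys} achieved the same effect on hyperbolic surfaces by integrating non-closed $1$-forms.
\item[(ii)] In higher rank these classes disappear. Irreducible lattices have no unbounded quasimorphisms \cite{BM1,BM2}, and for a lattice $\Gamma$ in a simple group $G$ the restriction $H^n_{cb}(G;\R)\to H^n_b(\Gamma;\R)$ is bijective for $n<2r$ \cite{MonodCrelle}.
\end{itemize}
The cocycle from which (i) starts does have an analog in every rank, namely Klingler's volume cocycle \cite{Klingler}. It has degree $r$ and takes values in the Steinberg representation. Monod calls the passage from a cocycle to an approximate cocycle \emph{quasification}, and in his ICM address he posed the following problem.

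\begin{problem}[{\cite[Problem~P]{MonodICM}}]
For a simple group of rank $r>0$ over a local field, quasify Klingler's cocycle so as to obtain new classes of degree $r+1$ and polynomial growth $r-1$, with coefficients in a suitable module.
\end{problem}

The closest earlier work known to us is that of Dumont \cite{Dumont}, who approached this problem by studying the growth of the volume cocycle in rank one. Theorem~\ref{ThmGroup} with $d=r-1$ solves the problem in all ranks. Our cochains depend on a ball in an apartment. A small ball gives a cocycle lifting Klingler's class (Proposition~\ref{PropKlingler}), and larger balls give the new classes. The modules we use are of type $\ell^1$; we make no claim about unitary modules for $G$.

Section~\ref{SecOutline} reduces the two theorems to four propositions and indicates where each of these is proved.

\section{Outline of the proof}\label{SecOutline}

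Let $X$ be the Bruhat--Tits building or the symmetric space of $G$. By a \emph{flat} we mean an apartment or a maximal flat of $X$. For a tuple $\sigma$ in a metric space we put $D(\sigma)=1+\diam\sigma$. The letter $C$ denotes constants which may change from line to line. We fix $d$ with $r-1\le d<r$.

We call a continuous equivariant $r$-cochain $q$ a \emph{quasicocycle} if its coboundary $\delta q$ has growth $r-1$. It then defines a class $[\delta q]\in EH^{r+1}_{(d)}$. This class vanishes precisely when
\begin{equation}\label{EqTrivial}
q=c+b,\qquad\text{where $c$ is a cocycle and $b$ has growth $d$.}
\end{equation}

We shall exclude \eqref{EqTrivial} by evaluating on large tori. A \emph{translation lattice} of a flat $F$ is a subgroup $\Lambda\cong\Z^r$ of $G$ which preserves $F$ and acts on it cocompactly by translations. It always comes with a basis $a_1,\dots,a_r$, and we orient $F$ accordingly. For an integer $L\ge1$ consider the chain
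\[
z_L=\sum_{\pi\in\mathfrak S_r}\sgn(\pi)\,\bigl(1,\ a_{\pi(1)}^L,\ a_{\pi(1)}^La_{\pi(2)}^L,\ \dots,\ a_{\pi(1)}^L\cdots a_{\pi(r)}^L\bigr)\in\R[\Lambda^{r+1}],
\]
which is the standard triangulation of a cube of side $L$. It is a cycle in the $\Lambda$-coinvariants, and $[z_L]=L^r[z_1]$ in $H_r(\Lambda;\R)$. The \emph{period} of a real-valued $\Lambda$-invariant $r$-cochain $q$ is
\[
\per_\Lambda q=\lim_{L\to\infty}L^{-r}q(z_L),
\]
provided that the limit exists. The vertices of $z_L$ have word length $O(L)$. Since $d<r$, a decomposition \eqref{EqTrivial} therefore implies
\begin{equation}\label{EqPeriod}
\per_\Lambda q=c(z_1).
\end{equation}

Suppose first that $X$ is a building. Fix an oriented apartment $A$. For a closed ball $B\subset A$ of positive radius, let $J_B$ be its pointwise stabilizer, a compact open subgroup of $G$. For an oriented flat $F$ define $\chi^B_F\colon G/J_B\to\{0,\pm1\}$ as follows. If $gB\not\subset F$, then $\chi_F^B(g)=0$. Otherwise $\chi^B_F(g)=\pm1$, according as $g\colon B\to F$ preserves or reverses the orientation.

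\begin{proposition}\label{PropCounting}
For every such ball $B$ there is a quasicocycle $q_B$ of $G$ with values in $\ell^1(G/J_B)\subset L^1(G)$ such that
\[
\per_\Lambda\langle u,q_B\rangle=\int_{\Lambda\backslash G}u\,\chi^B_F
\]
for every translation lattice $\Lambda$ of a flat $F$ and every left $\Lambda$-invariant $u\in L^\infty(G)$.
\end{proposition}

The periods of a cocycle, by contrast, can be computed one chamber at a time.

\begin{proposition}\label{PropAdditive}
Let $c$ be a continuous $r$-cocycle of $G$ with values in $L^1(G)$, and let $\Lambda$ be a translation lattice of $A$. There is a $G$-equivariant map $\psi$ from the oriented chambers of $X$ to $L^1(G)$, changing sign with the orientation, such that
\[
\sum_{\lambda\in\Lambda}\lambda\cdot c(z_1)=\sum_{e\subset A}\psi(e)
\]
almost everywhere on $G$. Here $e$ runs over the chambers of $A$, oriented as $A$ is, and both sums converge absolutely almost everywhere.
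\end{proposition}

\begin{proof}[Proof of Theorem~\ref{ThmGroup}]
Choose concentric balls $B_0\subset B_1\subset\cdots$ in $A$ such that $B_0$ lies in an open chamber and, for each $n\ge1$, some wall meets the interior of $B_n$ but misses $B_{n-1}$. We claim that the classes $[\delta q_{B_n}]$, $n\ge 1$, are linearly independent.

Suppose that $q=\sum_{m=1}^nt_mq_{B_m}$ satisfies \eqref{EqTrivial}, with $t_n\neq0$. Evaluating the cocharacters of the maximal split torus of $A$ at a uniformizer gives a translation lattice $\Lambda$ of $A$. By \eqref{EqPeriod} and the two propositions,
\begin{equation}\label{EqAdditive}
\sum_{m=1}^nt_m\chi_F^{B_m}=\sum_{e\subset F}\psi(e)
\end{equation}
almost everywhere for $F=A$. By equivariance the same holds for every oriented flat $F$.

Take a wall which meets the interior of $B_n$ and misses $B_{n-1}$. It cuts $A$ into half-apartments $E_1$ and $E_2$. As $X$ is thick, the wall bounds a third half-apartment $E_3$ such that $E_1\cup E_3$ and $E_2\cup E_3$ are flats. Orient the $E_i$ so that they have the same boundary. The oriented flats $E_1-E_2$, $E_2-E_3$ and $E_3-E_1$ add up to zero as chains. Hence the three corresponding left hand sides of \eqref{EqAdditive} add up to zero almost everywhere, and thus everywhere, since they are locally constant.

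Now evaluate at $g=1$. For $m<n$ the ball $B_m$ lies in exactly two of the three flats, with opposite orientations, and contributes nothing. The ball $B_n$ lies only in $A$. Therefore $t_n=0$, a contradiction.
\end{proof}

For Lie groups, Proposition~\ref{PropCounting} is replaced by a higher rank version of the construction of Barge and Ghys.

\begin{proposition}\label{PropForms}
Let $X$ be a symmetric space, $\Gamma<G$ a finitely generated discrete subgroup, and $\omega$ a smooth $\Gamma$-invariant $r$-form on $X$ with $\|\dd\omega\|_\infty<\infty$. Then there is a real-valued quasicocycle $q_\omega$ of $\Gamma$ such that
\[
\per_\Lambda q_\omega=\int_{\Lambda\backslash F}\omega
\]
whenever $\Lambda<\Gamma$ is a translation lattice of a flat $F$.
\end{proposition}

A flat is \emph{periodic} if it has a translation lattice contained in $\Gamma$. The following facts are known.

\begin{proposition}\label{PropFlats}
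Let $\Gamma$ be as in Theorem~\ref{ThmLattice}. There are infinitely many $\Gamma$-orbits of periodic flats, and each of them is a locally finite family. An element of $\Gamma$ which preserves a flat preserves its orientation.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{ThmLattice}]
The group $\Gamma$ is finitely generated, and $\beta=\dim H^r(\Gamma;\R)$ is finite. In the $p$-adic case this holds because $\Gamma$ is cocompact. In the real case $\Gamma\backslash X$ has finite homotopy type \cite{BGS}.

Given $m$, choose periodic flats $F_1,\dots,F_m$ in distinct orbits, with translation lattices $\Lambda_j<\Gamma$, and let $\mathcal F$ be the union of their orbits. We shall find real-valued quasicocycles $q_1,\dots,q_m$ of $\Gamma$ such that
\begin{equation}\label{EqDiagonal}
\per_{\Lambda_j}q_i=0\quad(i\ne j),\qquad \per_{\Lambda_i}q_i>0.
\end{equation}

If $X$ is a building, choose $h_i\in G$ mapping $A$ to $F_i$ and respecting the orientations. By local finiteness there is a ball $B$ so large that, for each $i$, the only member of $\mathcal F$ containing $h_iB$ is $F_i$. Let $u_i$ be the characteristic function of $\Gamma h_iJ_B$, and restrict $q_i=\langle u_i,q_B\rangle$ to $\Gamma$. If $\chi^B_{F_j}(\gamma h_i)\neq0$, then $\gamma^{-1}F_j=F_i$. So $i=j$, and the value is $+1$ because $\gamma$ preserves the orientation of $F_i$. Proposition~\ref{PropCounting} gives \eqref{EqDiagonal}.

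If $X$ is a symmetric space, distinct flats meet in a nowhere dense subset of either. So there is a small open ball in $X$ which meets $F_i$ and no other member of $\mathcal F$. Choose an $r$-form $\eta_i$ with compact support in this ball and $\int_{F_i}\eta_i=1$, and put $\omega_i=\sum_{\gamma\in\Gamma}\gamma^*\eta_i$. Then
\[
\int_{\Lambda_j\backslash F_j}\omega_i=\sum_{\gamma\in\Gamma/\Lambda_j}\int_{\gamma F_j}\eta_i .
\]
A term vanishes unless $\gamma F_j=F_i$, in which case it equals $1$. Thus $q_i=q_{\omega_i}$ satisfies \eqref{EqDiagonal}.

By \eqref{EqDiagonal}, the periods identify the span of the $q_i$ with $\R^m$. If $q$ in this span has $[\delta q]=0$, then by \eqref{EqPeriod} its vector of periods lies in the image of a fixed linear map $H^r(\Gamma;\R)\to\R^m$. Hence $\dim EH^{r+1}_{(d)}(\Gamma;\R)\ge m-\beta$, and $m$ was arbitrary.
\end{proof}

Section~\ref{SecFlats} contains the proofs of Proposition~\ref{PropFlats} and Corollary~\ref{CorReal}. The two constructions, Propositions~\ref{PropCounting} and~\ref{PropForms}, are carried out in Sections~\ref{SecBuilding} and~\ref{SecSymmetric}, which are independent of each other. In Section~\ref{SecCocycles} we prove Proposition~\ref{PropAdditive} and relate our cochains to Klingler's class.

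\section{The role of the periodic flats}\label{SecFlats}

\begin{proof}[Proof of Proposition~\ref{PropFlats}]
Local finiteness holds because $\Gamma$ acts properly and a translation lattice acts cocompactly on its flat. An element which preserves a flat normalizes the corresponding maximal split torus. If it reverses the orientation, its linear part has the eigenvalue $-1$, and so does its adjoint action on the Lie algebra of the torus. This is excluded by neatness.

Fix a flat $F_0$. We claim that the set $\mathcal P$ of those $g\in G$ for which $gF_0$ is periodic is dense. The set $\mathcal P$ depends only on the commensurability class of $\Gamma$, so we may assume that $\Gamma$ is irreducible. In rank one the claim is the density of closed geodesics. In higher rank $\Gamma$ is arithmetic and has dense commensurator \cite[Ch.\,IX]{Margulis}. As the commensurator preserves $\mathcal P$, one periodic flat suffices. For Lie groups it is provided by \cite[Thm.\,2.8]{PR}. In the $p$-adic case $\Gamma$ contains a hyperbolic element whose set of minimal displacement is an apartment \cite{CC}. The centralizer of this element in the cocompact group $\Gamma$ acts cocompactly on that apartment, which is therefore periodic.

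For a fixed periodic flat $F$, the set of $g$ with $gF_0\in\Gamma\cdot F$ is closed by local finiteness, and it has Haar measure zero. Finitely many such sets cannot cover $\mathcal P$.
\end{proof}

Periods do not depend on the choice of a base point. We state this for finitely supported probability measures in place of points, extending cochains multilinearly. The chain $z_L\mu$ is obtained from $z_L$ by replacing each vertex $\lambda$ by $\lambda\mu$.

\begin{lemma}\label{LemBasepoint}
Let $\Lambda\cong\Z^r$ act isometrically on a metric space $Y$. Let $q\colon Y^{r+1}\to\R$ be invariant and satisfy $|\delta q(\sigma)|\le CD(\sigma)^{r-1}$. If $\mu$ and $\mu'$ are finitely supported probability measures on $Y$, then $q(z_L\mu')-q(z_L\mu)=O(L^{r-1})$.
\end{lemma}

\begin{proof}
The prism operator
\[
h(\lambda_0,\dots,\lambda_n)=\sum_{i=0}^n(-1)^i(\lambda_0\mu,\dots,\lambda_i\mu,\lambda_i\mu',\dots,\lambda_n\mu')
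\]
is equivariant and satisfies $z_L\mu'-z_L\mu=\partial hz_L+h\partial z_L$. We have $q(h\partial z_L)=0$, since $\partial z_L$ vanishes in the coinvariants. The chain $hz_L$ has bounded $\ell^1$-norm and consists of tuples of diameter $O(L)$, so $\delta q(hz_L)=O(L^{r-1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorReal}]
Choose $\theta\in C_c(G)$ with $\theta\ge0$ and $\sum_{\gamma\in\Gamma}\theta(\gamma^{-1}g)=1$ for all $g$. Let $\mu(g)$ be the probability measure on $\Gamma$ which gives $\gamma$ the mass $\theta(\gamma^{-1}g)$. For a real-valued quasicocycle $q$ of $\Gamma$ put
\[
Q(g_0,\dots,g_r)(h\Gamma)=q\bigl(\mu(h^{-1}g_0),\dots,\mu(h^{-1}g_r)\bigr).
\]
This is a quasicocycle of $G$ with values in $C(G/\Gamma)$, because the inclusion of $\Gamma$ in $G$ is a quasi-isometry. Restricting $Q$ to $\Gamma$ and evaluating at the coset $\Gamma$ gives a cochain with the same periods as $q$, by Lemma~\ref{LemBasepoint}. If $[\delta Q]=0$, these are therefore the periods of a class in $H^r(\Gamma;\R)$. We conclude by the dimension count in the proof of Theorem~\ref{ThmLattice}.
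\end{proof}

\section{Counting cochains on buildings}\label{SecBuilding}

In this section $X$ is a building, and we prove Proposition~\ref{PropCounting}. The idea is to minimize convex combinations of distance functions, as for Kleiner's barycentric simplices \cite{Kleiner}. In place of the usual metric we take a regular polyhedral Finsler metric, of the kind used by Kapovich and Leeb \cite{KL} on symmetric spaces.

\subsection{A polyhedral distance}

We use the following standard facts \cite{AB,Tits}. The building $X$ is a thick, locally finite CAT(0) complex of dimension $r$. The action of $G$ is proper, preserves types, and is transitive on pairs consisting of an apartment and one of its chambers. Two apartments are related by an element of $G$ fixing their intersection. The stabilizer of $A$ acts on $A$ through the affine Weyl group $W_a$. For a chamber $e$ of a flat $F$, the retraction $\rho_{F,e}\colon X\to F$ agrees with an element of $G$ on every apartment containing $e$.

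We regard $A$ as a Euclidean vector space whose origin $o$ is a special vertex, and write $W$ for the group of linear parts of $W_a$. Let $S\subset A$ be the $W$-orbit of the sum of the positive roots. Then $S=-S$, the set $S$ spans $A$, and
\begin{equation}\label{EqRegular}
\langle s,\nu\rangle\ne0\quad\text{for every $s\in S$ and every unit normal $\nu$ of a wall.}
\end{equation}
Thus $\|v\|_S=\max_{s\in S}\langle s,v\rangle$ is a $W$-invariant norm. For each $v\in A$ choose an element $s(v)\in S$ attaining the maximum. On an open Weyl chamber, $s(v)$ is unique and constant. By $W$-invariance, the set $S$ and the norm make sense in every apartment. For $x,y\in X$ put
\[
f_y(x)=\|y-x\|_S,
\]
computed in any apartment containing both points. This is comparable to $\dist(x,y)$.

\begin{lemma}\label{LemConvex}
Every retraction $\rho$ satisfies $f_{\rho y}(\rho x)\le f_y(x)$. The function $f_y$ is convex along geodesics, and on each chamber it is a maximum of affine functions with gradients in $S$.
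\end{lemma}

\begin{proof}
Cut the segment $[x,y]$ into pieces lying in chambers. The retraction preserves the $\|\cdot\|_S$-length of each piece, so the first claim follows from the triangle inequality in the target flat. For $x$ in a chamber $e$ of a flat $F$ we have $f_y(x)=\|\rho_{F,e}(y)-x\|_S$, which gives the last claim. Together these facts show that
\[
f_y(x)=\max_{e\subset F}\|\rho_{F,e}(y)-x\|_S\qquad(x\in F).
\]
So $f_y$ is convex on every flat, and every geodesic segment lies in a flat.
\end{proof}

The regularity condition \eqref{EqRegular} prevents minimum sets from branching.

\begin{lemma}\label{LemFlat}
Let $Y$ be the set of minima of a convex combination $\sum_it_if_{y_i}$. Suppose that $Y$ contains a non-empty open subset $U$ of a chamber $e$ of a flat $F$. Then $\rho=\rho_{F,e}$ maps $Y$ isometrically onto a convex subset of $F$.
\end{lemma}

\begin{proof}
The set $Y$ is convex. Choose $y=y_i$ with $t_i>0$. A sum of convex functions is constant on a segment only if each summand is affine there. So $f_y$ is affine on every segment in $Y$.

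After shrinking $U$ we may assume that $f_y$ agrees on $U$ with an affine function $\ell$ on $F$ whose gradient $s$ lies in $S$. Let $x\in U$ and $x'\in Y$. The functions $f_y$ and $\ell\circ\rho$ are affine on $[x,x']$ and agree near $x$. Hence $f_y=\ell\circ\rho$ on all of $Y$.

Let $Y^\circ$ be the set of points of open chambers which have a neighborhood contained in $Y$. It is dense in $Y$. Indeed, any $x'\in Y$ lies in an apartment containing $e$, and there the convex hull of $U$ and $x'$ is a convex subset of $Y$ with non-empty interior. By perturbing two points of $Y^\circ$ inside a common apartment, we can arrange that the segment between them meets no cell of codimension at least $2$.

Consider such a segment. Whenever it meets a panel, it passes transversally from one chamber to a different one. Either $\rho$ is an isometry on the union of these two chambers, or it maps them onto the same chamber. In the second case the velocity $v$ of the image path is replaced by its reflection in a wall with unit normal $\nu$. The derivative of $\ell\circ\rho$ then jumps by $-2\langle v,\nu\rangle\langle s,\nu\rangle$, which is non-zero by \eqref{EqRegular}. This is impossible, since $\ell\circ\rho=f_y$ is affine on the segment. So the segment is mapped to a straight segment of the same length.

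By density, $\rho$ is isometric on $Y$. It then maps geodesics in $Y$ to straight segments, so $\rho(Y)$ is convex.
\end{proof}

\subsection{Definition of the cochain}

Choose $\varepsilon>0$ such that the convex hull of any subset of $S$ either contains $0$ or has distance at least $\varepsilon$ from $0$. Fix a point $p\in A$ of Euclidean norm less than $\varepsilon$ which lies in no proper affine subspace spanned by points of $S$. For $s_0,\dots,s_r\in S$ let $\wind(s_0,\dots,s_r)\in\{0,\pm1\}$ be the degree at $p$ of the affine simplex with these vertices. The boundary of an affine $(r+1)$-simplex in $A$ has degree zero at $p$. Together with the choice of $\varepsilon$ this gives
\begin{equation}\label{EqWind}
\delta\wind=0,\qquad\quad\wind(s_0,\dots,s_r)\ne0\ \Longrightarrow\ 0\in\operatorname{conv}(s_0,\dots,s_r).
\end{equation}

Fix a ball $B\subset A$ with center $x_0$, and write $J=J_B$. Constants may depend on $B$. We say that $y\in X$ has \emph{slope $s\in S$ at $gJ$} if the function $f_y(gx)+\langle s,x\rangle$ of $x\in B$ is constant. A point has at most one slope at $gJ$, and it may have none. For $y_0,\dots,y_r\in X$ define
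\[
q(y_0,\dots,y_r)(gJ)=
\begin{cases}
\wind(s_0,\dots,s_r)&\text{if each $y_i$ has a slope $s_i$ at $gJ$,}\\
0&\text{otherwise.}
\end{cases}
\]
This is a $G$-equivariant map from $X^{r+1}$ to functions on $G/J$. We put
\[
q_B(g_0,\dots,g_r)=q(g_0o,\dots,g_ro),
\]
which is a locally constant function of the $g_i$.

\subsection{The growth of the coboundary}

\begin{lemma}\label{LemDefect}
For $\sigma\in X^{r+1}$, every coset $gJ$ in the support of $q(\sigma)$ satisfies $\dist(gx_0,\sigma)\le CD(\sigma)$, and $\|q(\sigma)\|_1\le CD(\sigma)^r$. For $\tau\in X^{r+2}$ we have $\|\delta q(\tau)\|_1\le CD(\tau)^{r-1}$.
\end{lemma}

\begin{proof}
Let $\sigma=(y_0,\dots,y_r)$ and $D=D(\sigma)$. Fix one of the boundedly many tuples $(s_0,\dots,s_r)$ on which $\wind$ is non-zero, and let $\Omega\subset G/J$ be the set of cosets at which the $y_i$ have these slopes. We may assume that $\Omega$ is not empty.

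By \eqref{EqWind} there is a convex combination with $\sum t_is_i=0$. Let $Y$ be the set of minima of $\varphi=\sum t_if_{y_i}$. For $gJ\in\Omega$ the function $\varphi$ is constant on $gB$, which contains an open subset of $X$. As $\varphi$ is convex,
\begin{equation}\label{EqInY}
gB\subset Y\qquad(gJ\in\Omega).
\end{equation}
For $x\in Y$ we have $\min_if_{y_i}(x)\le\varphi(x)\le\varphi(y_0)\le CD$. So $Y$ lies in the ball of radius $CD$ about $y_0$.

By Lemma~\ref{LemFlat}, a retraction followed by an element of $G$ gives an isometry $\iota$ of $Y$ onto a convex body in $A$. For $gJ\in\Omega$, the map $\iota\circ g\colon B\to A$ is isometric. On a small open set it agrees with an element $w_g\in W_a$, since it preserves types. Hence it agrees with $w_g$ on all of $B$. As $\iota$ is injective, $w_g$ determines $g|_B$ and thus $gJ$. The balls $w_gB$ lie in a ball of radius $CD$, so $\#\Omega\le CD^r$. This proves the claims on $q(\sigma)$.

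Now let $y\in X$ be any further point. The function $f_y\circ\iota^{-1}$ on $\iota(Y)$ is convex. By Lemma~\ref{LemConvex} it is locally affine, with gradient in $S$, on a dense open set. A convex function has at most one supporting affine function with a given gradient. So $f_y\circ\iota^{-1}$ is the maximum of affine functions with distinct gradients in $S$. It is therefore affine on every ball in $\iota(Y)$ which avoids a certain family of at most $(\#S)^2$ hyperplanes. If $y$ has no slope at $gJ\in\Omega$, then $w_gB$ must meet one of these hyperplanes. Inside a ball of radius $CD$, at most $CD^{r-1}$ of the balls $wB$, $w\in W_a$, meet a given hyperplane. Hence
\begin{equation}\label{EqNoSlope}
\#\{gJ: q(\sigma)(gJ)\ne0\text{ and $y$ has no slope at $gJ$}\}\le CD(\sigma)^{r-1}.
\end{equation}

Finally suppose that $\delta q(\tau)(gJ)\ne0$. Then $q(\sigma)(gJ)\neq0$ for some face $\sigma$ of $\tau$. The remaining vertex of $\tau$ has no slope at $gJ$, since $\delta\wind=0$. As $|\delta q(\tau)|\le r+2$ pointwise, the last claim follows from \eqref{EqNoSlope}.
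\end{proof}

Since $\dist(go,o)\le C|g|$, the lemma shows that $q_B$ is a quasicocycle with values in $\ell^1(G/J)$.

\subsection{Computation of the periods}

By equivariance and Lemma~\ref{LemBasepoint}, it suffices to treat $F=A$ and to compute the limit of $L^{-r}\langle u,q(z_Lo)\rangle$. We may normalize the Haar measure so that $J$ has mass one, and average $u$ so that it is a function on $G/J$. The cosets $gJ$ with $gB\subset A$ are identified with the elements $w\in W_a$ by $g|_B=w|_B$. Under this identification $\chi^B_A(w)=\det w$.

Let $\sigma=(y_0,\dots,y_r)\in A^{r+1}$. We first show that $q(\sigma)$ is supported on $W_a$. Let $gJ$ be in the support, and let $Y\supset gB$ be the minimum set of \eqref{EqInY}. A retraction onto $A$ fixes the $y_i$, so by Lemma~\ref{LemConvex} it maps $Y$ into $Y\cap A$. In particular $Y$ contains an open subset of a chamber $e$ of $A$. The retraction $\rho_{A,e}$ is the identity on $Y\cap A$, and it is injective on $Y$ by Lemma~\ref{LemFlat}. Therefore $Y\subset A$, as required.

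Next we compare $q(\sigma)$ with the function
\[
\kappa(\sigma)(w)=\wind\bigl(s(v_0),\dots,s(v_r)\bigr),\qquad v_i=w^{-1}y_i-x_0,
\]
on $W_a$. For any $v$ in the convex hull of the $v_i$ we have
\begin{equation}\label{EqHalfspace}
\langle s(v_i),v\rangle\ge\|v_i\|_S-\|v_i-v\|_S\ge\|v\|_S-CD(\sigma).
\end{equation}
By \eqref{EqWind}, it follows that $\kappa(\sigma)(w)=0$ unless $wx_0$ is within distance $CD(\sigma)$ of $\sigma$. The same is true of $q(\sigma)(w)$. Moreover $f_{y_i}(wx)=\|w^{-1}y_i-x\|_S$, so the two values agree unless one of the balls $w^{-1}y_i-B$ meets a reflection hyperplane of $W$. In that case $wB$ meets one of boundedly many hyperplanes through the $y_i$. Hence
\begin{equation}\label{EqKappa}
\|q(\sigma)-\kappa(\sigma)\|_1\le CD(\sigma)^{r-1}.
\end{equation}

Let $\Lambda_L<\Lambda$ be the subgroup of $L$-th powers. The translates of $z_Lo$ under $\Lambda_L$ form an oriented triangulation of $A$. Fix $w\in W_a$, and let $\Theta\colon A\to A$ be the map which is affine on each simplex and sends each vertex $y$ to $s(w^{-1}y-x_0)$. By \eqref{EqHalfspace} and the choice of $\varepsilon$, for $x$ outside a compact set the vector $\Theta(x)$ has length at least $\varepsilon$ and positive inner product with $w^{-1}x-x_0$. On a large union of cubes, the degree of $\Theta$ at $p$ thus equals its degree at $0$. This in turn equals the degree of $x\mapsto w^{-1}x-x_0$. In other words,
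\[
\sum_{\lambda\in\Lambda_L}\kappa(\lambda z_Lo)(w)=\det w .
\]
Since $\kappa$ is equivariant and $u$ is $\Lambda$-invariant, we obtain
\[
\langle u,\kappa(z_Lo)\rangle=\sum_{w\in\Lambda_L\backslash W_a}u(w)\det w=L^r\int_{\Lambda\backslash G}u\,\chi_A^B .
\]
By \eqref{EqKappa}, replacing $\kappa$ by $q$ changes this by $O(L^{r-1})$. This proves Proposition~\ref{PropCounting}.

\section{Fillings in symmetric spaces}\label{SecSymmetric}

In this section $X=G/K$ is a symmetric space with base point $o$, and we prove Proposition~\ref{PropForms}. We fill each simplex of dimension at most $r$ by boundedly many flat pieces and a remainder of lower order. We then estimate the resulting $r$-cycles by flowing them towards a regular point at infinity. This flow is the standard tool for linear isoperimetric inequalities above the rank, see \cite{Leuzinger}. Flatness of the pieces will save one power of the diameter.

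\subsection{Two lemmas on flats}

Let $G=K\exp(\afr)N$ be an Iwasawa decomposition. Let $P$ be the corresponding minimal parabolic subgroup, $\bar N$ the opposite unipotent group, and $W$ the Weyl group, with representatives in $K$. Put $F_0=\exp(\afr)o$. For $w\in W$ let $\nfr_w$ be the Lie algebra of $w\bar Nw^{-1}$, and write $Y_\alpha$ for the root components of $Y\in\nfr_w$. We use two standard facts.
\begin{itemize}
\item For every $x\in X$ there is a unique $Y\in\nfr_w$ with $x\in\exp(Y)F_0$.
\item The maps $Y\mapsto\exp(Y)wP$ are diffeomorphisms from the $\nfr_w$ onto open sets which cover $G/P$.
\end{itemize}
For $b>0$ put $\Omega_w=\{Y\in\nfr_w:|Y_\alpha|\le b\text{ for all }\alpha\}$. We claim that, if $b$ is large enough,
\begin{equation}\label{EqCover}
G/P=\bigcup_w\exp(\Omega_w)wP\qquad\text{and}\qquad X=\bigcup_w\exp(\Omega_w)F_0 .
\end{equation}
The first equality follows from compactness. For the second, write $x=kao$ with $k\in K$ and $\log a$ in the closed positive chamber. By the first equality, $k=w\bar np$ with $\bar n\in\bar N$ and $p\in P$ in fixed compact sets. Then $a^{-1}pa$ is uniformly bounded, so $a^{-1}pao=\bar n'a'o$ with $a'\in\exp(\afr)$ and $\bar n'\in\bar N$ uniformly bounded. Now
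\[
x=w\,\bar n\,(a\bar n'a^{-1})\,aa'o,
\]
and $a\bar n'a^{-1}$ is uniformly bounded as well. Enlarging $b$ gives the second equality. We fix such a $b$.

The first lemma is a coarse analog of a covering property of apartments in affine buildings \cite{Hitzelberger}.

\begin{lemma}\label{LemCover}
There is a constant $C$ with the following property. For every flat $F$ and every $x\in X$, there are polyhedra $Q_w$ covering $F$ and elements $g_w\in G$, indexed by $W$, such that $Q_w$ is defined by at most $C$ affine inequalities, $x\in g_wF$, and $\dist(y,g_wy)\le C$ for $y\in Q_w$.
\end{lemma}

\begin{proof}
We may assume $F=F_0$. Let $g_w=\exp(Y_w)$, where $Y_w\in\nfr_w$ and $x\in g_wF_0$. Put
\[
Q_w=\{e^vo: v\in\afr,\ e^{-\alpha(v)}|Y_{w,\alpha}|\le b\text{ for all }\alpha\}.
\]
The condition says that $\Ad(e^{-v})Y_w\in\Omega_w$. Since $e^{-v}x\in\exp(\Ad(e^{-v})Y_w)F_0$, the $Q_w$ cover $F_0$ by \eqref{EqCover} and uniqueness. For $y=e^vo\in Q_w$, the distance $\dist(y,g_wy)=\dist(o,\exp(\Ad(e^{-v})Y_w)o)$ is uniformly bounded.
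\end{proof}

For $\xi\in G/P$ and $y\in X$, let $\afr(y,\xi)\subset T_yX$ be the tangent space of the unique flat through $y$ which has $\xi$ as a chamber at infinity. For an $r$-vector $\zeta$ at $y$, let $\zeta^\perp$ be its component orthogonal to the line $\bigwedge^r\afr(y,\xi)$.

\begin{lemma}\label{LemTilt}
Let $\zeta$ be the unit tangent $r$-vector field of an oriented flat $F$, and let $E\subset F$ be a ball of radius $R\ge1$. Then $\int_E|\zeta^\perp|\le CR^{r-1}$, where $C$ is independent of $F$, $E$ and $\xi$.
\end{lemma}

\begin{proof}
We may assume $F=F_0$. By equivariance, the value of $|\zeta^\perp|$ at $e^vo$ is $\vartheta(e^{-v}\xi)$ for a fixed Lipschitz function $\vartheta$ on $G/P$. This function vanishes at the points $wP$. Whenever $\xi$ lies in the open set belonging to $w$, write $\xi=\exp(Y_w)wP$ with $Y_w\in\nfr_w$. By \eqref{EqCover}, for every $v$ there is such a $w$ with $\Ad(e^{-v})Y_w\in\Omega_w$. Therefore
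\[
\vartheta(e^{-v}\xi)\le C\sum_{w,\alpha}\phi\bigl(e^{-\alpha(v)}|Y_{w,\alpha}|\bigr),
\]
where $\phi(t)=t$ for $t\le b$ and $\phi(t)=0$ for $t>b$. Each summand has integral at most $b/|\alpha|$ along every line orthogonal to $\ker\alpha$. The lemma follows from Fubini's theorem.
\end{proof}

\subsection{Tame currents}

We work with compactly supported normal currents, write $\M$ for the mass, and use the homotopy formula \cite[4.1.9]{Federer}. A \emph{flat simplex} is the current of an affine simplex in a flat.

Let $x\in X$, $D\ge1$ and $0\le n\le r$. An $n$-current is \emph{tame at $(x,D)$, with constant $C$}, if it is a sum of at most $C$ signed flat simplices and a remainder of mass at most $CD^{n-1}$, all supported in the ball of radius $CD$ about $x$. For $n=0$ we require the remainder to vanish, and by a $0$-cycle we mean a $0$-current of total weight zero. In the next two lemmas, the constant in the conclusion depends only on $X$ and on the constant in the hypothesis.

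\begin{lemma}\label{LemFill}
For $1\le n\le r$, every $(n-1)$-cycle $Z$ which is tame at $(x,D)$ bounds an $n$-current which is tame at $(x,D)$.
\end{lemma}

\begin{proof}
Let $\Cone$ denote the geodesic cone from $x$, so that $\partial\Cone Z=Z$. For $n=1$ the cone consists of boundedly many geodesic segments, and we are done. Let $n\ge2$.

By non-positive curvature, coning multiplies the mass of a current supported in the ball of radius $CD$ about $x$ by at most $CD$. So the cone over the remainder of $Z$ has mass at most $CD^{n-1}$. It remains to find, for each flat $(n-1)$-simplex $\Delta$ of $Z$, a tame current with boundary
\[
\partial\Cone\Delta=\Delta-\Cone\partial\Delta .
\]

After cutting $\Delta$ into boundedly many simplices, we may assume that it lies in one polyhedron $Q_w$ of Lemma~\ref{LemCover}. Put $\Delta'=g_w\Delta$. As $x$ and $\Delta'$ lie in a common flat, $\Cone\Delta'$ is a flat simplex. Let $\Pi$ be the operator of the geodesic homotopy from $g_w$ to the identity, so that
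\[
\partial\Pi\Delta=\Delta-\Delta'-\Pi\partial\Delta,\qquad\partial\Pi\partial\Delta=\partial\Delta-\partial\Delta'.
\]
Each stage of this homotopy is $1$-Lipschitz, and its tracks over $Q_w$ have bounded length. Hence $\M(\Pi\Delta)\le CD^{n-1}$ and $\M(\Pi\partial\Delta)\le CD^{n-2}$. The current
\[
\Cone\Delta'+\Pi\Delta+\Cone\Pi\partial\Delta
\]
is therefore tame, and its boundary is $\Delta-\Cone\partial\Delta$.
\end{proof}

\begin{lemma}\label{LemTop}
If $Z$ is an $r$-cycle which is tame at $(x,D)$, then $|Z(\omega)|\le CD^{r-1}\|\dd\omega\|_\infty$ for every smooth $r$-form $\omega$.
\end{lemma}

\begin{proof}
Let $\xi$ be the base point of $G/P$, and let $h\in\afr$ be a unit vector in the open positive chamber. Consider the flow $\Phi_t(ne^vo)=ne^{v+th}o$, where $n\in N$ and $v\in\afr$. Its velocity at $y$ lies in $\afr(y,\xi)$. Its differential preserves the splitting into $\afr(y,\xi)$ and the orthogonal complement. It is isometric on the first summand, and for $t\ge0$ it contracts the second by a factor $e^{-\epsilon t}$, where $\epsilon=\min_{\alpha>0}\alpha(h)>0$.

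The wedge product of the velocity with $\bigwedge^r\afr(y,\xi)$ is zero. Thus every $r$-vector $\zeta$ satisfies
\[
|\dot\Phi_t\wedge\Phi_{t*}\zeta|\le e^{-\epsilon t}|\zeta^\perp|\qquad(t\ge0).
\]
Let $T_t$ be the current swept out by $Z$ during the time interval $[0,t]$, so that $\partial T_t=\Phi_{t*}Z-Z$. We integrate the last inequality over each summand of $Z$. The remainder contributes at most a constant times its mass to $\M(T_t)$. Each flat simplex contributes at most $CD^{r-1}$, by Lemma~\ref{LemTilt}. So $\M(T_t)\le CD^{r-1}$ for all $t\ge0$.

It remains to show that $\Phi_{t*}Z(\omega)\to0$. The cycle $\Phi_{t*}Z$ has mass at most $\M(Z)$. Its support lies within distance $\eta_t$ of $F_0$, where $\eta_t\to0$. Its nearest point projection to $F_0$ is a compactly supported $r$-cycle in $\R^r$, and hence zero. The geodesic homotopy to this projection fills $\Phi_{t*}Z$ with mass at most $\eta_t\M(Z)$. This gives the claim.
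\end{proof}

\subsection{Proof of Proposition~\ref{PropForms}}

For $\sigma=(\gamma_0,\dots,\gamma_n)\in\Gamma^{n+1}$, let $D(\sigma)$ refer to the word metric. We construct a $\Gamma$-equivariant chain map $\varphi$ from $\R[\Gamma^{n+1}]$ to $n$-currents, for $n\le r$, such that $\varphi(\sigma)$ is tame at $(\gamma_0o,D(\sigma))$ with a uniform constant. Put $\varphi(\gamma)=\gamma o$. Inductively, for tuples with $\gamma_0=1$ fill the tame cycle $\varphi(\partial\sigma)$ by Lemma~\ref{LemFill}, and extend equivariantly.

Define $q_\omega(\sigma)=\varphi(\sigma)(\omega)$. For $\tau\in\Gamma^{r+2}$ the cycle $\varphi(\partial\tau)$ is tame. By Lemma~\ref{LemTop}, $q_\omega$ is a quasicocycle.

Let $\Lambda<\Gamma$ be a translation lattice of $F$, and choose $y\in F$. Let $\varphi'$ be the chain map which sends $(\lambda_0,\dots,\lambda_n)\in\Lambda^{n+1}$ to the affine simplex in $F$ with vertices $\lambda_iy$. It is tame as well, with a constant depending on $y$. The same induction gives $\Lambda$-equivariant maps $\Psi$ from $\R[\Lambda^{n+1}]$ to $(n+1)$-currents, for $n\le r-1$, with tame values on tuples and with
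\[
\partial\Psi=\varphi-\varphi'-\Psi\partial .
\]
In degree $r$ the right hand side still takes tuples to tame cycles. We apply Lemma~\ref{LemTop} to its value on $z_L$. The term $(\Psi\partial z_L)(\omega)$ vanishes, because $\omega$ is invariant and $\partial z_L$ is zero in the coinvariants. Thus
\[
q_\omega(z_L)=\varphi'(z_L)(\omega)+O(L^{r-1})=L^r\int_{\Lambda\backslash F}\omega+O(L^{r-1}),
\]
and the proposition follows.

\section{Quasicocycles vs.\ cocycles}\label{SecCocycles}

We return to the case where $X$ is a building, and write $C_\bullet(X)$ for its real cellular chain complex.

\subsection{Proof of Proposition~\ref{PropAdditive}}

Let $\mathcal M_n$ be the space of compactly supported signed Radon measures on $G^{n+1}$. With the usual boundary operator, $\mathcal M_\bullet$ is a resolution of $\R$; a contraction is given by coning from $1\in G$.

There is a $G$-equivariant chain map $\tau\colon C_\bullet(X)\to\mathcal M_\bullet$ over the identity of $\R$. To construct it inductively, choose a cell $e$ in each orbit. Its stabilizer is compact and fixes $e$ pointwise. Fill the cycle $\tau(\partial e)$, average the filling over the stabilizer, and extend equivariantly. For an oriented chamber $e$ put
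\[
\psi(e)=\int c\ \dd\tau(e)\in L^1(G).
\]

The complexes $C_\bullet(A)$ and $\R[\Lambda^{\bullet+1}]\subset\mathcal M_\bullet$ are free resolutions of $\R$ over $\R[\Lambda]$. A homotopy equivalence between them takes the fundamental class of the torus $\Lambda\backslash A$ to $[z_1]$. Any two $\Lambda$-equivariant chain maps $C_\bullet(A)\to\mathcal M_\bullet$ over the identity of $\R$ are equivariantly homotopic. For a left $\Lambda$-invariant $u\in L^\infty(G)$, the function $\langle u,c\rangle$ defines a $\Lambda$-invariant cocycle on $\mathcal M_\bullet$. It follows that
\[
\langle u,c(z_1)\rangle=\sum_{e}\langle u,\psi(e)\rangle,
\]
where $e$ runs over representatives of the finitely many $\Lambda$-orbits of chambers of $A$. As $u$ is arbitrary, the integrable functions $c(z_1)$ and $\sum_e\psi(e)$ have the same sum of $\Lambda$-translates in $L^1(\Lambda\backslash G)$. This is the assertion of the proposition.

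\subsection{Relation to Klingler's cocycle}

Let $\St$ be the smooth Steinberg representation of $G$ over $\R$. The space $H^r_c(G;\St)$ is one-dimensional \cite[Ch.\,X]{BW}, and Klingler's volume cocycle represents a generator \cite{Klingler}. The last proposition is not needed for the theorems. It explains in what sense the cochains $q_B$ quasify that cocycle.

\begin{proposition}\label{PropKlingler}
Let $B$ be contained in an open chamber, so that $J_B$ is an Iwahori subgroup $I$. Then $q_B$ is a cocycle with values in $\R[G/I]$. Its image under a non-zero $G$-map $\R[G/I]\to\St$ represents a generator of $H^r_c(G;\St)$.
\end{proposition}

\begin{proof}
A retraction maps $y\in Go$ to a special vertex. All hyperplanes through a special vertex which are parallel to walls are themselves walls. So $f_y$ is affine on every chamber, and $y$ has a slope at every coset. By \eqref{EqWind}, $q_B$ is a cocycle. It has a non-zero period by Proposition~\ref{PropCounting}, so its class is non-zero.

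The cohomology of a smooth module $V$ is computed by the equivariant cellular cochains on $X$ \cite[Ch.\,X]{BW}. Thus, naturally in $V$,
\[
H^r_c(G;V)=V^I\Big/\sum_{i=0}^rV^{P_i},
\]
where $P_i=I\cup Is_iI$ and the $s_i$ are the simple reflections of $W_a$. For $V=\R[G/I]$, the space $V^I$ is spanned by the characteristic functions of the double cosets $IwI$. The characteristic function of $P_iwI=IwI\sqcup Is_iwI$ is $P_i$-invariant. So the quotient is spanned by the characteristic function of $I$, and $[q_B]$ is a non-zero multiple of its class.

For $V=\St$, the space $V^I$ is a line and all $V^{P_i}$ vanish. A non-zero $G$-map $\R[G/I]\to\St$ sends the characteristic function of $I$ to a non-zero vector of this line, and the proposition follows.
\end{proof}

\end{document}
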